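\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\e}{\textnormal{e}}
\newcommand{\ii}{\textnormal{i}}
\newcommand{\dx}{\,\mathrm{d}}
\DeclareMathOperator{\spann}{span}

\begin{document}

\title{Null Controllability of the Heat Equation by a Moving Point and the Critical Regularity of Its Trajectory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A source acting in any open set can steer the heat equation exactly to zero, but in dimension $d\ge 2$ a source at a fixed point cannot.
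We ask whether a single point suffices if it moves along a regular trajectory.
On every connected compact Riemannian manifold and on every smooth bounded domain the answer is affirmative.
The control is bounded, and the trajectory is infinitely differentiable, arbitrarily slow and confined to an arbitrarily small ball.
For analytic metrics and Euclidean domains we determine the critical regularity.
Such trajectories exist in the Gevrey class of order $s$ if $s>d/2$, and they do not exist if $s<d/2$.
In particular, no analytic trajectory works in dimension three or higher.
For moving actuators of dimension $k$, the critical order is $d/(2k+2)$ whenever this number is at least one.
The controls are signed quadrature rules along very short tours that are exact on the low eigenfunctions of the Laplace--Beltrami operator.
\end{abstract}

Steering a temperature distribution exactly to zero in finite time is a model problem of control theory.
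It can be solved by a source supported in an arbitrary open set \cite{FI96,LR95}, and much later work aims at shrinking this support.
Sets of positive measure suffice \cite{AEWZ14}.
So do sets of sufficiently large Hausdorff dimension \cite{BM23,GLMO24} and certain specially constructed thinner sets \cite{GLMO24}.
The extreme case is a single point, where only one scalar function of time is at our disposal.
In dimension $d=1$, the outcome depends on arithmetic properties of the point \cite{Dol73}.
For $d\ge 2$ a fixed point never works: either some eigenfunction vanishes there, or the eigenvalues $\lambda_j$ are simple, and then the functions $\e^{-\lambda_jt}$ have no biorthogonal family by the theorems of Weyl and M\"untz.

It is therefore natural to let the point move, as discussed by Lions \cite{Lio92}.
Khapalov \cite{Kha94} constructed in every dimension curves along which the supremum of the temperature dominates the final state, see also \cite{Kha17}.
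They are built from countably many space-time points and, as far as we know, come without a bound on their speed.
Castro and Zuazua \cite{CZ05} treated regular motions of points and of lower-dimensional manifolds and obtained \emph{approximate} controllability.
To the best of our knowledge, it has remained open whether \emph{null} controllability can be achieved for $d\ge 2$ by a point of bounded speed, and how regular such a motion can be.
The question has three equivalent or closely related readings:
\begin{itemize}
\item A laser spot or an electrode is carried by a mechanical device, so that its speed and acceleration are limited. Can it replace a distributed source?
\item By duality, a single thermometer travels through the body. Does its record determine the final state in a Lipschitz stable way?
\item A control is a signed measure on a space-time curve with infinitely many prescribed moments. Which curves carry such measures?
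\end{itemize}

We start from the last reading and use the idea of Ehler, Gr\"af, Neumayer and Steidl \cite{EGNS21}.
They replace a measure on a manifold by a measure on one curve, which tours the nodes of a quadrature rule that is exact on all eigenfunctions with eigenvalues up to $r^2$.
Matching lower bounds come from fooling functions.
Their weights are positive, and exactness then requires a length of order $r^{d-1}$, see \cite{Ehl26,EG23}.
This is incompatible with bounded speed as $r\to\infty$.
However, controls may change sign, and dissipation pays for weights as large as $\exp(r^{2-\varepsilon})$.
We spend this budget on contracting the tour until it is shorter than every power of $1/r$.
The tours for $r=2^j$ are then concatenated as in the method of Lebeau and Robbiano \cite{LR95}.

We obtain two results.
First, on every connected compact manifold and every smooth bounded domain, the heat equation is null controllable in any time by a point moving along a $C^\infty$ trajectory.
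Second, for analytic metrics, we prove upper and lower bounds that identify $d/2$ as the critical Gevrey order of the trajectory.
Here the nodes are placed on a Cantor set, and a determinant argument spreads them over time, one scale after the other.
All proofs are given for actuators of any dimension $k<d$, which is the setting of \cite{CZ05}.
Our lower bound is a dimension count of the kind used to show that Gevrey curves of small order are pluripolar \cite{CLP05}.
In that analogy, the upper bounds correspond to the smooth non-pluripolar curve of Diederich and Forn\ae ss \cite{DF82}.

Section~\ref{sec:basics} introduces the control system and the known estimates that we use.
In Section~\ref{sec:tours}, null controllability is reduced to the existence of tours.
Section~\ref{sec:general} treats general smooth manifolds.
The lower and upper bounds in Gevrey classes are the subject of Section~\ref{sec:gevrey}.
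Section~\ref{sec:conclusions} lists what remains open, and Appendix~\ref{sec:appendix} contains two interpolation lemmas.

%------------------------------------------------------------
\section{Heat equation and moving actuators}\label{sec:basics}
%------------------------------------------------------------
Our standing assumption is that
\begin{quotation}
$\X$ is a $d$-dimensional connected, compact, smooth Riemannian manifold without boundary, or a bounded, connected, open subset of $\R^d$ with smooth boundary.
\end{quotation}
In the second case, the Laplacian $\Delta$ carries Dirichlet conditions.
Let $(\varphi_j)_j$ be a real orthonormal basis of $L^2(\X)$ with $-\Delta\varphi_j=\lambda_j\varphi_j$.
We write $\|\cdot\|$ for the norm of $L^2(\X)$ and $|\cdot|$ for the maximum norm of vectors, and we set
\[
\Pi_r\coloneqq\spann\{\varphi_j:\lambda_j\le r^2\},\qquad n_r\coloneqq\dim\Pi_r .
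\]
Weyl's law and Sobolev's embedding give for large $r$ and $v\in\Pi_r$ that\footnote{Constants $c,C$ and those hidden in $\lesssim$, $\gtrsim$, $\sim$ are positive and may change from line to line. They may depend on $\X$ and on fixed parameters, but never on $r$ or on the functions and subspaces chosen in $\Pi_r$.}
\begin{equation}\label{eq:weyl}
n_r\sim r^d,\qquad \|v\|_{L^\infty}+r^{-1}\|\nabla v\|_{L^\infty}\lesssim r^d\|v\| .
\end{equation}
We fix $x_0\in\X$ and a chart centered at $x_0$ whose range contains $[-1,1]^d$, and we identify points with their coordinates.
The chart may be chosen inside any neighborhood of $x_0$.
Put $B_\delta\coloneqq[-\delta,\delta]^d$.
For fixed $\delta$, the following spectral inequality is contained in \cite{JL99,LZ98}.
Its dependence on $\delta$, which is needed only in Section~\ref{sec:general}, is due to Laurent and L\'eautaud.

\begin{theorem}[\cite{LL21}]\label{thm:spectral}
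There is a constant $C$ such that
\[
\|v\|\le\delta^{-Cr}\max_{B_\delta}|v|\qquad\text{for all } r\ge1,\ v\in\Pi_r,\ 0<\delta\le\tfrac12 .
\]
\end{theorem}

Next, we describe the actuator.
Fix its dimension $k\in\{0,\dots,d-1\}$ and a time $T>0$, and set
\[
m\coloneqq k+1,\qquad P\coloneqq[-1,1]^k,\qquad Z\coloneqq[0,T]\times P .
\]
For $k=0$, the set $P$ is a point of unit mass.
A \emph{trajectory} is a $C^1$ map $\gamma\colon Z\to\X$.
For a control $h\in L^1(Z)$, we consider
\begin{equation}\label{eq:heat}
\partial_ty-\Delta y=\int_Ph(t,p)\,\delta_{\gamma(t,p)}\dx p,\qquad y(0)=y_0 .
\end{equation}
For $k=0$ the right-hand side is $h(t)\delta_{\gamma(t)}$.
As state space we take the space $H^{-d}$ with norm
\[
\|y\|_{H^{-d}}^2\coloneqq\sum_j(1+\lambda_j)^{-d}|\langle y,\varphi_j\rangle|^2 .
\]
The map $x\mapsto\delta_x$ is bounded and continuous with values in $H^{-d}$.
Hence, Duhamel's formula defines a solution $y\in C([0,T],H^{-d})$ for every $y_0\in H^{-d}$.
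For $0\le a\le b\le T$ and $v\in\Pi_r$, it satisfies
\begin{align}
\|y(b)\|_{H^{-d}}&\le\|y(a)\|_{H^{-d}}+C\|h\|_{L^1([a,b]\times P)},\label{eq:apriori}\\
\langle y(b),v\rangle&=\bigl\langle y(a),\e^{(b-a)\Delta}v\bigr\rangle+\int_a^b\!\!\int_Ph(t,p)\bigl(\e^{(b-t)\Delta}v\bigr)\bigl(\gamma(t,p)\bigr)\dx p\dx t .\label{eq:duality}
\end{align}
We call $\gamma$ \emph{controlling} if there is a constant $C$ such that every $y_0\in H^{-d}$ admits a control $h$ with $\|h\|_{L^\infty(Z)}\le C\|y_0\|_{H^{-d}}$ and $y(T)=0$.
All controlling trajectories below are small perturbations of the resting actuator
\[
\gamma_0(t,p)\coloneqq(p/2,0)\in\R^k\times\R^{d-k},
\]
which for $k=0$ is the point $x_0$.

\begin{remark}[Moving sensors]
If $\gamma$ is controlling, then \eqref{eq:duality} with $y_0=\e^{T\Delta}v$ yields
\[
\|\e^{T\Delta}v\|\lesssim\int_0^T\!\!\int_P\bigl|\bigl(\e^{t\Delta}v\bigr)\bigl(\gamma(T-t,p)\bigr)\bigr|\dx p\dx t,\qquad v\in\bigcup_r\Pi_r .
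\]
Thus, a sensor traveling backwards along $\gamma$ observes the final state stably.
\end{remark}

%------------------------------------------------------------
\section{Tours and exact quadrature}\label{sec:tours}
%------------------------------------------------------------
In this section, we reduce the control problem to a family of finite-dimensional ones.
Let $\beta\in(0,\frac12]$ and $\tau\coloneqq r^{-\beta}$.
For $v\in\Pi_r$ and $g\colon\R\times P\to\R^d$, define
\begin{equation}\label{eq:fv}
U_v(t,x)\coloneqq\bigl(\e^{(\tau-t)\Delta}v\bigr)(x),\qquad f_v(t,p)\coloneqq U_v\bigl(t,(\gamma_0+g)(t,p)\bigr).
\end{equation}
A smooth map $g$ is an \emph{$(r,\beta)$-tour} if it vanishes for $t\notin[0,\tau]$, satisfies $\|g\|_{C^1}\le\frac12$, and
\begin{equation}\label{eq:tour}
\|v\|\le\exp\bigl(r^{2-\beta/2}\bigr)\max_{[0,\tau]\times P}|f_v|\qquad\text{for all }v\in\Pi_r .
\end{equation}
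Every tour carries quadrature rules that are exact on $\Pi_r$.

\begin{lemma}[Exact quadrature]\label{lem:quad}
Let $g$ be an $(r,\beta)$-tour, where $r$ is sufficiently large in terms of $\beta$.
Then, for every $y\in H^{-d}$, there is $h\in L^\infty([0,\tau]\times P)$ with $\|h\|_{L^\infty}\le\exp(r^{2-\beta/3})\|y\|_{H^{-d}}$ and
\[
\bigl\langle y,\e^{\tau\Delta}v\bigr\rangle+\int_0^\tau\!\!\int_Phf_v\dx p\dx t=0\qquad\text{for all }v\in\Pi_r .
\]
\end{lemma}

\begin{proof}
Let $\|v\|=1$ and $\eta\coloneqq\exp(-r^{2-\beta/2})$.
By \eqref{eq:weyl} and $\partial_tU_v=-\Delta U_v$, the function $f_v$ has Lipschitz constant $\lesssim r^{d+2}$ on $[0,\tau]\times P$.
In view of \eqref{eq:tour}, we have $|f_v|\ge\eta/2$ on a cube of side length $\gtrsim\eta r^{-d-2}$.
Hence,
\[
\|f_v\|_{L^1}\gtrsim\eta^{m+1}r^{-m(d+2)},\qquad\text{while}\qquad|\langle y,\e^{\tau\Delta}v\rangle|\lesssim r^d\|y\|_{H^{-d}} .
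\]
Therefore, $f_v\mapsto-\langle y,\e^{\tau\Delta}v\rangle$ is a well-defined linear functional on a subspace of $L^1([0,\tau]\times P)$.
For large $r$, its norm is at most $\exp(r^{2-\beta/3})\|y\|_{H^{-d}}$.
The Hahn--Banach theorem provides $h$.
\end{proof}

The next proposition is the iteration of \cite{LR95}, with tours in place of an open set.

\begin{proposition}\label{prop:concat}
Fix $\beta\in(0,\frac12]$ and let $r_j\coloneqq2^j$.
Suppose that $g_j$ is an $(r_j,\beta)$-tour for every large $j$ and that $\sum_j\|g_j\|_{C^1}<\infty$.
Put $a_j\coloneqq T-2\sum_{i\ge j}r_i^{-\beta/4}$.
Then, for all sufficiently large $J$, the trajectory
\[
\gamma(t,p)\coloneqq\gamma_0(t,p)+\sum_{j\ge J}g_j(t-a_j,p)
\]
is controlling.
\end{proposition}

\begin{proof}
Let $J$ be so large that $a_J\ge0$ and set $h=0$ on $[0,a_J]$.
For $j\ge J$, we split $[a_j,a_{j+1}]$ into an initial interval of length $r_j^{-\beta}$ and a remaining one of length at least $r_j^{-\beta/4}$.
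On the first interval, only the summand $g_j$ is active.
There we use the translated control from Lemma~\ref{lem:quad} for the state $y(a_j)$.
By \eqref{eq:duality}, the state at the end of this interval is orthogonal to $\Pi_{r_j}$.
On the second interval we set $h=0$, so that the norm of the state decreases at least by the factor $\exp(-r_j^{2-\beta/4})$.
Together with \eqref{eq:apriori}, this gives for large $J$ that
\[
\|y(a_{j+1})\|_{H^{-d}}\le\exp\bigl(-\tfrac12r_j^{2-\beta/4}\bigr)\|y(a_j)\|_{H^{-d}} .
\]
Consequently, the control on $[a_{j+1},a_{j+2}]$ is bounded by
\[
\exp\bigl(r_{j+1}^{2-\beta/3}-\tfrac12r_j^{2-\beta/4}\bigr)\|y_0\|_{H^{-d}},
\]
and the exponential factor tends to zero.
Thus, $\|h\|_{L^\infty(Z)}\lesssim\|y_0\|_{H^{-d}}$, and continuity of $y$ implies $y(T)=\lim_jy(a_j)=0$.
\end{proof}

%------------------------------------------------------------
\section{Control on general manifolds}\label{sec:general}
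%------------------------------------------------------------
It remains to construct short tours.
We select their nodes by the classical principle of Fekete.

\begin{lemma}\label{lem:fekete}
Let $V$ be a Euclidean space with orthonormal basis $v_1,\dots,v_n$.
Let $\mathcal L_1,\dots,\mathcal L_n$ be compact sets of linear functionals with $\|v\|\le A\max_{\ell\in\mathcal L_j}|\ell(v)|$ for all $v\in V$ and all $j$.
If $\ell_j\in\mathcal L_j$, $j=1,\dots,n$, maximize the modulus of $\det(\ell_j(v_i))_{i,j}$, then
\[
\bigl|\det(\ell_j(v_i))_{i,j}\bigr|\ge A^{-n}\qquad\text{and}\qquad\|v\|\le nA\max_j|\ell_j(v)|,\quad v\in V .
\]
\end{lemma}

\begin{proof}
Choose functionals $\tilde\ell_j\in\mathcal L_j$ successively as follows.
Take a unit vector $v$ annihilated by $\tilde\ell_1,\dots,\tilde\ell_{j-1}$ and then $\tilde\ell_j$ with $|\tilde\ell_j(v)|\ge1/A$.
The distance of $\tilde\ell_j$ from the span of its predecessors is at least $1/A$, which proves the first claim.
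Now let $w_1,\dots,w_n\in V$ be the basis dual to the maximizer.
By Cramer's rule and maximality, $|\ell(w_j)|\le1$ for all $\ell\in\mathcal L_j$.
Hence $\|w_j\|\le A$, and the second claim follows from $v=\sum_j\ell_j(v)w_j$.
\end{proof}

\begin{theorem}[Smooth trajectories]\label{thm:smooth}
For all $T,\eta>0$ and $N\in\N$, there is a controlling trajectory $\gamma\in C^\infty(Z,\X)$ with $\|\gamma-\gamma_0\|_{C^N}\le\eta$.
\end{theorem}

\begin{proof}
1. First, we choose the nodes.
Let $\beta=\frac12$, $\delta\coloneqq\exp(-\sqrt r)$, $n\coloneqq n_r$ and $t_j\coloneqq j\tau/(n+1)$ for $j=1,\dots,n$.
Since $\|v\|\le\exp(r^2\tau)\|U_v(t_j,\cdot)\|$, Theorem~\ref{thm:spectral} shows that the sets
\[
\mathcal L_j\coloneqq\bigl\{v\mapsto U_v(t_j,x):x\in B_\delta\bigr\}
\]
satisfy the assumption of Lemma~\ref{lem:fekete} on $V=\Pi_r$ with $A=\exp(Cr^{3/2})$.
For large $r$, we obtain points $x_j\in B_\delta$ with
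\[
\|v\|\le\exp\bigl(r^{7/4}\bigr)\max_j|U_v(t_j,x_j)|,\qquad v\in\Pi_r .
\]

2. Next, we visit these nodes.
Take $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi(0)=1$ and put
\[
g(t,p)\coloneqq\sum_{j=1}^nx_j\,\chi\bigl((n+1)(t-t_j)/\tau\bigr).
\]
Then $(\gamma_0+g)(t_j,0)=x_j$, and \eqref{eq:weyl} gives $\|g\|_{C^M}\le C_M\e^{-\sqrt r}r^{(d+1)M}$ for every $M$.
Thus, $g$ is an $(r,\frac12)$-tour for large $r$.
For each $M$, these bounds are summable over $r=2^j$, so that Proposition~\ref{prop:concat} with large $J$ yields the assertion.
\end{proof}

%------------------------------------------------------------
\section{Control along Gevrey trajectories}\label{sec:gevrey}
%------------------------------------------------------------
To measure regularity beyond $C^\infty$, we need an analytic structure.
From now on, we suppose in addition that
\begin{quotation}
$\X$ is a real analytic manifold with a real analytic metric, or a Euclidean domain as before.
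\end{quotation}
We begin with the lower bound.
The upper bound is then established in two steps: we first find a very thin set of nodes, and afterwards a tour through them.

\subsection{Gevrey classes and lower bounds}
Let $s\ge1$.
A smooth trajectory belongs to the \emph{Gevrey class} $G^s$ if, locally on $Z$ and in analytic charts, there is $R>0$ with
\[
|\partial^\alpha\gamma|\le R^{|\alpha|+1}(\alpha!)^s\qquad\text{for all }\alpha\in\N_0^m,
\]
where $|\alpha|$ denotes the order of the multi-index.
The class $G^1$ consists of the analytic trajectories.

We also need that eigenfunction sums extend holomorphically.
For $v\in\Pi_r$, the function
\[
w(x,\rho)\coloneqq\sum_j\langle v,\varphi_j\rangle\cosh\bigl(\rho\sqrt{\lambda_j}\bigr)\varphi_j(x)
\]
solves $\Delta w+\partial_\rho^2w=0$ on $\X\times(-1,1)$ and has $L^2$ norm at most $2\e^r\|v\|$.
Solutions of elliptic equations with analytic coefficients satisfy $|\partial^\alpha w|\le C^{|\alpha|+1}\alpha!\,\|w\|_{L^2}$ on compact subsets of a chart, see \cite{MN57}.
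Hence, in an analytic chart around any point, all $v\in\Pi_r$ with $r\ge1$ extend holomorphically to a complex neighborhood that does not depend on $r$, and there
\begin{equation}\label{eq:holo}
|v|\le\e^{Cr}\|v\| .
\end{equation}
We take our fixed chart at $x_0$ to be analytic and rescale it so that \eqref{eq:holo} holds near the closed unit polydisc in $\C^d$.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $1\le s<d/(2k+2)$ and let $\gamma$ be any trajectory of class $G^s$.
Then there is $y_0\in L^2(\X)$ such that no control $h\in L^1(Z)$ leads to $y(T)=0$.
\end{theorem}

\begin{proof}
We construct fooling functions.
In this proof, $U_v$ and $f_v$ are defined as in \eqref{eq:fv}, with $T$ in place of $\tau$ and $\gamma$ in place of $\gamma_0+g$.
Let $v\in\Pi_r$ with $\|v\|=1$.

1. First, we estimate the derivatives of $f_v$.
By compactness, finitely many charts and one constant $R$ suffice for all of $Z$.
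For $z=(t,p)\in Z$ and $N\in\N$, let $\pi(\zeta)$ be the Taylor polynomial of degree $N$ of $\zeta\mapsto\gamma(z+\zeta)$.
Its coefficient of $\zeta^\alpha$ is bounded by $R(RN^{s-1})^{|\alpha|}$.
Put $\rho\coloneqq cN^{1-s}$ with a small constant $c\le1$.
For complex $|\zeta|\le\rho$, the point $\pi(\zeta)$ stays in the neighborhood of $\gamma(z)$ where \eqref{eq:holo} is valid.
Therefore,
\[
\zeta\mapsto U_v\bigl(t+\zeta_1,\pi(\zeta)\bigr)
\]
is holomorphic on this polydisc and bounded by $\exp(Cr^2)$.
Its derivatives at $0$ agree with those of $f_v$ at $z$ up to order $N$.
Cauchy's estimate yields for every real direction $u$ with $|u|\le1$ that
\begin{equation}\label{eq:dirder}
|\partial_u^Nf_v(z)|\le N!\,\rho^{-N}\exp(Cr^2),\qquad z\in Z .
\end{equation}

2. Next, we choose $v$.
Take a grid in $Z$ with $\lesssim N^{(s-1)m}$ points such that each point of $Z$ is within distance $\rho/2$ of it.
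We require that all derivatives of $f_v$ of order less than $N$ vanish on the grid.
These are $\lesssim N^{sm}$ linear conditions on $v$.
For $N\coloneqq\lfloor c\,r^{d/(sm)}\rfloor$ with small $c$, their number is less than $n_r$, so they have a solution with $\|v\|=1$.
Taylor's formula and \eqref{eq:dirder} imply
\[
\max_Z|f_v|\le2^{-N}\exp(Cr^2),\qquad\text{whereas}\qquad\|\e^{T\Delta}v\|\ge\exp(-Tr^2).
\]

3. Since $d/(sm)>2$, letting $r\to\infty$ shows that the set
\[
S\coloneqq\Bigl\{\e^{T\Delta}v:v\in\bigcup_r\Pi_r,\ \max_Z|f_v|\le1\Bigr\}
\]
is unbounded in $L^2(\X)$.
By the uniform boundedness principle, there is $y_0\in L^2(\X)$ such that $\langle y_0,\cdot\rangle$ is unbounded on $S$.
If some $h$ led to $y(T)=0$, then \eqref{eq:duality} would bound this functional on $S$ by $\|h\|_{L^1(Z)}$.
\end{proof}

\subsection{Nodes on Cantor sets}\label{sec:cantor}
In Section~\ref{sec:general}, all nodes were displaced by the same amount.
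To reach the critical order, slow displacements must be much larger than fast ones.
This leads to nodes on a Cantor set.

For the rest of the section, let $s>\max\{1,d/(2m)\}$, so that $\theta\coloneqq d/(sm)<2$.
Fix $\varepsilon>0$ with $\max\{1,\theta\}+3\varepsilon\le2$ and set
\[
L\coloneqq\lceil1/\varepsilon\rceil,\qquad s'\coloneqq\frac{1+s}2,\qquad\beta\coloneqq\frac\varepsilon2\min\{1,s-s'\}.
\]
These numbers do not depend on $r$.
With a constant $C_0$ chosen in the next lemma, we further put
\[
\tau=r^{-\beta},\qquad K\coloneqq r^2\tau,\qquad Q\coloneqq\bigl\lceil(C_0r)^{1/L}\bigr\rceil,\qquad\delta_l\coloneqq\exp\bigl(-r^\varepsilon Q^{\theta l}\bigr),\quad l=1,\dots,L,
\]
and define the Cantor set
\[
\mathcal C\coloneqq\Bigl\{\sum_{l=1}^L\delta_lb_l:b_l\in\{0,\dots,Q-1\}\Bigr\}\subset\R .
\]

\begin{lemma}\label{lem:cantor}
There is a constant $C_0$ such that, for all sufficiently large $r$,
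\[
\|v\|\le\e^K\max_{\mathcal C^d}|v|\qquad\text{for all }v\in\Pi_r .
\]
\end{lemma}

\begin{proof}
For large $r$, we have $\delta_{l+1}\le\delta_l/(2Q)$ and $\mathcal C\subset[0,\frac18]$.
Two points of $\mathcal C$ whose digits first differ at level $l$ have distance at least $\delta_l/2$.
In particular, $\mathcal C$ has $Q^L\ge C_0r$ elements.
For each $x\in\mathcal C$, at most $Q^{L-l+1}$ points first differ from $x$ at level $l$.
Hence, the quantity $A\coloneqq\sum_{x\in\mathcal C}\prod_{x'\in\mathcal C\setminus\{x\}}|x-x'|^{-1}$ satisfies
\[
\log A\le L\log Q+\sum_{l=1}^LQ^{L-l+1}\bigl(r^\varepsilon Q^{\theta l}+1\bigr)\lesssim r^\varepsilon Q^{1+L\max\{1,\theta\}}\lesssim r^{2-\varepsilon}.
\]

Let $\|v\|=1$.
By \eqref{eq:holo} and Theorem~\ref{thm:spectral} with $\delta=\frac14$, there is a constant $C_1$, independent of $C_0$, such that $|v|\le\e^{C_1r}$ on the unit polydisc and $\max_{B_{1/4}}|v|\ge\e^{-C_1r}$.
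Now Lemma~\ref{lem:hermite} gives
\[
\e^{-C_1r}\le A^d\max_{\mathcal C^d}|v|+3^d\,2^{-C_0r}\e^{C_1r}.
\]
If $C_0$ is large enough, the last term is at most $\frac12\e^{-C_1r}$.
The claim follows because $\beta<\varepsilon$ implies $r^{2-\varepsilon}=o(K)$ and $r=o(K)$.
\end{proof}

\subsection{Upper bounds for Gevrey trajectories}For smooth maps on $\R^m$, we use the norm
\[
\|g\|_s\coloneqq\sum_{\alpha\in\N_0^m}(\alpha!)^{-s}\sup_{\R^m}|\partial^\alpha g| .
\]
It is submultiplicative by Leibniz' rule, and maps of finite norm are of class $G^s$.
To estimate it, note that $x^j/(j!)^\rho=\bigl(x^{j/\rho}/j!\bigr)^\rho\le\exp(\rho x^{1/\rho})$ for $x,\rho>0$.
Applying this to $2x$, we get
\begin{equation}\label{eq:series}
\sum_{j\ge0}\frac{x^j}{(j!)^\rho}\le2\exp\bigl(\rho(2x)^{1/\rho}\bigr).
\end{equation}
We also recall a case of the two-constants theorem \cite[Sec.~4.3]{Ran95}.
There is an absolute constant $\vartheta\in(0,1)$ such that every function $F$ that is holomorphic near $\{\kappa\in\C:|\kappa|\le2\}$ satisfies
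\begin{equation}\label{eq:twoconst}
|F(0)|\le\Bigl(\max_{|\kappa|\le2}|F(\kappa)|\Bigr)^{1-\vartheta}\Bigl(\max_{\kappa\in[1/2,1]}|F(\kappa)|\Bigr)^{\vartheta}.
\end{equation}
Finally, \eqref{eq:holo} and $K\ge r$ show that $U_v$ is holomorphic with
\begin{equation}\label{eq:Ubound}
|U_v(t,x)|\le\e^{CK}\|v\|\qquad\text{for }t\in\C,\ |t-\tau|\le2\tau,\quad x\in\C^d,\ |x|\le1 .
\end{equation}

Lemma~\ref{lem:cantor} evaluates a function at all nodes simultaneously, but a trajectory reaches them at different times.
The following lemma resolves this difficulty for determinants.
We divide $[0,\tau]$ into $W\coloneqq\lceil\log_2n_r\rceil+1$ \emph{windows} of equal length $4\tau_0$, where $\tau_0\coloneqq\tau/(4W)$.

\begin{lemma}\label{lem:window}
Let $r$ be sufficiently large, let $I$ be one of the windows, and let $v_1,\dots,v_n\in\Pi_r$ be orthonormal.
Then there are a smooth map $g\colon\R^m\to\R^d$, which vanishes for $t\notin I$ and satisfies $\|g\|_s\le\exp(-r^\varepsilon)$, and points $z_1,\dots,z_n\in I\times P$ such that the functions \eqref{eq:fv} fulfill
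\[
\bigl|\det\bigl(f_{v_i}(z_j)\bigr)_{i,j}\bigr|\ge\e^{-CnK}.
\]
\end{lemma}

\begin{proof}
Let $t_*$ be the midpoint of $I$ and $z_*\coloneqq(t_*,0)$.
Write $\mathcal A\coloneqq\{0,\dots,Q-1\}^d$.
For $z=(t,p)$, we abbreviate $U_v[z,x]\coloneqq U_v(t,x)$.

1. First, we select the nodes at the frozen time $t_*$.
By Lemma~\ref{lem:cantor}, we have
\[
\|v\|\le\e^K\|U_v(t_*,\cdot)\|\le\e^{2K}\max_{\mathcal C^d}|U_v(t_*,\cdot)|,\qquad v\in\Pi_r .
\]
Thus, Lemma~\ref{lem:fekete} provides points $x_j=\sum_{l=1}^L\delta_lb_{j,l}$ with $b_{j,l}\in\mathcal A$ such that
\begin{equation}\label{eq:D0}
\bigl|\det\bigl(U_{v_i}(t_*,x_j)\bigr)_{i,j}\bigr|\ge\e^{-2nK}.
\end{equation}
We denote their tails by $\xi_j^{l}\coloneqq\sum_{l'>l}\delta_{l'}b_{j,l'}$, so that $\xi_j^0=x_j$ and $\xi_j^L=0$.

2. Next, we set up a schedule.
Let $M\coloneqq\lceil Q^{d/m}\rceil$ and fix an injective map $\nu\colon\mathcal A\to\{0,\dots,M-1\}^m$.
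Put $\tau_l\coloneqq\tau_0(4M)^{-l}$.
Given numbers $\kappa_1,\dots,\kappa_l\in[\frac12,1]$, define
\[
z^l(b)\coloneqq z_*+\sum_{l'=1}^l\kappa_{l'}\tau_{l'}\nu(b_{l'}),\qquad b=(b_1,\dots,b_l)\in\mathcal A^l .
\]
We have $\sum_{l''>l'}M\tau_{l''}\le\tau_{l'}/3$.
Therefore, these points lie in $z_*+[0,\tau_0/3]^m$ and have mutual distances at least $\tau_l/2-\tau_l/3=\tau_l/6$.
Lemma~\ref{lem:interp}, applied to each component, yields an entire map $g_l\colon\C^m\to\C^d$, real on $\R^m$, with
\begin{gather}
g_l\bigl(z^l(b)\bigr)=\delta_lb_l\quad\text{for all }b\in\mathcal A^l,\label{eq:glvalues}\\
\sup_{\R^m}|\partial^\alpha g_l|\le CQ\delta_l(C/\tau_l)^{|\alpha|},\qquad|g_l(z)|\le CQ\delta_l\quad\text{if }|\operatorname{Im}z|\le\tau_l .\label{eq:glbounds}
\end{gather}
Set $\gamma_l\coloneqq\gamma_0+g_1+\dots+g_l$, $z_j^l\coloneqq z^l(b_{j,1},\dots,b_{j,l})$, $z_j^0\coloneqq z_*$, and
\[
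D_l\coloneqq\det\Bigl(U_{v_i}\bigl[z_j^l,\gamma_l(z_j^l)+\xi_j^l\bigr]\Bigr)_{i,j}.
\]
Since $\gamma_0(z_*)=0$, the determinant $D_0$ is the one in \eqref{eq:D0}.

3. Now, we choose $\kappa_1,\dots,\kappa_L$ successively so that $|D_l|\ge\exp(-c_lnK)$, where $c_0=2$ and the $c_l$ do not depend on $r$.
Assume that $\kappa_1,\dots,\kappa_{l-1}$ and $g_1,\dots,g_{l-1}$ have been fixed.
For $\kappa\in\C$, let
\[
z_j(\kappa)\coloneqq z_j^{l-1}+\kappa\tau_l\nu(b_{j,l}),\qquad
F(\kappa)\coloneqq\det\Bigl(U_{v_i}\bigl[z_j(\kappa),\gamma_{l-1}(z_j(\kappa))+\xi_j^{l-1}\bigr]\Bigr)_{i,j}.
\]
If $|\kappa|\le2$, then $|z_j(\kappa)-z_j^{l-1}|\le2M\tau_l=\tau_{l-1}/2$.
By \eqref{eq:glbounds}, the spatial arguments in $F$ then have modulus at most $\tau_0+CQ\delta_1<1$.
Hence, $F$ is holomorphic near this disc, and \eqref{eq:Ubound} gives $|F|\le n!\,\e^{CnK}\le\e^{C'nK}$ on it.
As $F(0)=D_{l-1}$, inequality \eqref{eq:twoconst} provides $\kappa_l\in[\frac12,1]$ with
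\[
|F(\kappa_l)|\ge\exp(-c_lnK),\qquad c_l\coloneqq(c_{l-1}+C')/\vartheta .
\]
With this $\kappa_l$, we construct $g_l$ as in step 2.
Then $z_j(\kappa_l)=z_j^l$, and \eqref{eq:glvalues} implies
\[
\gamma_l(z_j^l)+\xi_j^l=\gamma_{l-1}(z_j^l)+\xi_j^{l-1}.
\]
In other words, $D_l=F(\kappa_l)$.
This completes the induction.
The number $L$ of steps is independent of $r$, so that $|D_L|\ge\e^{-CnK}$.

4. Finally, we localize in time.
Since $s'>1$, there is a function $\chi$ with support in $(-2,2)$, equal to $1$ on $[-1,1]$, and with $|\chi^{(j)}|\le C^{j+1}(j!)^{s'}$, see \cite[Sec.~1.3--1.4]{Hor83}.
Define
\[
g(t,p)\coloneqq\chi\bigl((t-t_*)/\tau_0\bigr)\sum_{l=1}^Lg_l(t,p),\qquad z_j\coloneqq z_j^L .
\]
The cutoff equals $1$ at all $z_j$, and $\xi_j^L=0$.
Hence, $\det(f_{v_i}(z_j))_{i,j}=D_L$.

It remains to bound $\|g\|_s$.
We have $\tau_0^{-1}\lesssim r^\beta\log r$.
By \eqref{eq:series} with $\rho=s-s'$ and the choice of $\beta$, the norm of the cutoff is at most
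\[
C\exp\bigl(C\tau_0^{-1/(s-s')}\bigr)=\exp\bigl(o(r^\varepsilon)\bigr).
\]
Further,
\[
\tau_l^{-1/s}\lesssim(r^\beta\log r)^{1/s}Q^{dl/(sm)}=o\bigl(r^\varepsilon Q^{\theta l}\bigr).
\]
Therefore, \eqref{eq:glbounds} and \eqref{eq:series} with $\rho=s$ give for large $r$ that
\[
\|g_l\|_s\le CQ\delta_l\exp\bigl(C\tau_l^{-1/s}\bigr)\le\exp\bigl(-\tfrac12r^\varepsilon Q^{\theta l}\bigr).
\]
Since $Q^\theta\to\infty$, submultiplicativity yields $\|g\|_s\le\exp(-r^\varepsilon)$.
\end{proof}

A lower bound on a determinant does not control the smallest singular value well enough.
However, it controls half of the singular values, and the remaining directions can be passed on to the next window.

\begin{proposition}\label{prop:tour}
For all sufficiently large $r$, there is an $(r,\beta)$-tour $g$ with $\|g\|_s\le W\exp(-r^\varepsilon)$.
\end{proposition}

\begin{proof}
1. First, we construct subspaces $\Pi_r=V_1\supset V_2\supset\cdots$.
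If $n\coloneqq\dim V_w\ge1$, apply Lemma~\ref{lem:window} in the $w$-th window to an orthonormal basis of $V_w$.
This gives a map $g^{(w)}$ and points $z_1,\dots,z_n$.
Let
\[
E_w\colon\Pi_r\to\R^n,\qquad E_wv\coloneqq\bigl(f_v(z_j)\bigr)_{j=1}^n,
\]
where $\R^n$ carries the Euclidean norm $\|\cdot\|_2$.
By \eqref{eq:Ubound}, the norm of $E_w$ is at most $\e^{CK}$.
The product of the $n$ singular values of $E_w|_{V_w}$ is at least $\e^{-CnK}$.
If $\varsigma\le1$ is the $\lceil n/2\rceil$-th largest of them, then this product is at most $\varsigma^{n/2}\e^{CnK}$.
Hence, in any case, the $\lceil n/2\rceil$ largest singular values are at least $\e^{-4CK}$.
Let $V_{w+1}\subset V_w$ be spanned by right singular vectors belonging to the other $\lfloor n/2\rfloor$ singular values.
The dimension is at least halved in each step, so that $V_{w_*}=\{0\}$ for some $w_*\le W+1$.

We put $g\coloneqq\sum_{w<w_*}g^{(w)}$.
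The norm bound is clear, and it implies $\|g\|_{C^1}\le\frac12$ for large $r$.
Since the summands live in different windows, the entries of each $E_wv$ are values of the function $f_v$ associated with $g$.

2. Next, we verify \eqref{eq:tour}.
Let $v\in\Pi_r$ and $\omega\coloneqq\max_{[0,\tau]\times P}|f_v|$.
Denote by $P_w$ the orthogonal projector onto $V_w$ and set $e_w\coloneqq\|v-P_wv\|$.
By the choice of $V_{w+1}$,
\[
\|P_wv-P_{w+1}v\|\le\e^{4CK}\|E_wP_wv\|_2\le\e^{4CK}\bigl(\sqrt{n_r}\,\omega+\e^{CK}e_w\bigr).
\]
Thus, $e_{w+1}\le\e^{C'K}(e_w+\omega)$.
Since $e_1=0$ and $e_{w_*}=\|v\|$, we conclude that $\|v\|\le\e^{C''KW}\omega$.
Now \eqref{eq:tour} follows from $KW\lesssim r^{2-\beta}\log r$.
\end{proof}

We can now state the counterpart of Theorem~\ref{thm:lower}.

\begin{theorem}[Upper bound]\label{thm:upper}
Let $s>\max\{1,d/(2k+2)\}$.
For all $T,\eta>0$, there is a controlling trajectory $\gamma$ of class $G^s$ with $\|\gamma-\gamma_0\|_s\le\eta$.
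\end{theorem}

\begin{proof}
The bounds $W\exp(-r^\varepsilon)$ in Proposition~\ref{prop:tour} are summable over $r=2^j$, and the norm $\|\cdot\|_s$ is invariant under translations.
Hence, the assertion follows from Proposition~\ref{prop:concat} with large $J$.
\end{proof}

For $k=0$, the two theorems combine as follows.

\begin{corollary}[Moving point]\label{cor:point}
Let $d\ge2$, $T>0$ and $s\ge1$, and consider $\partial_ty-\Delta y=h(t)\delta_{\gamma(t)}$.
\begin{itemize}
\item[i)] If $s>d/2$, then every nonempty open subset of $\X$ contains a curve $\gamma$ of class $G^s$ and of arbitrarily small speed such that each $y_0\in L^2(\X)$ can be steered to zero at time $T$ by some $h\in L^\infty(0,T)$.
\item[ii)] If $s<d/2$, then no curve of class $G^s$ in $\X$ has this property, even if $h\in L^1(0,T)$ is allowed.
\end{itemize}
\end{corollary}

\begin{remark}[Analytic motions]
Theorem~\ref{thm:lower} excludes all analytic trajectories as soon as $d>2k+2$.
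In this range, approximate controllability results for analytic motions, such as those studied in \cite{CZ05}, cannot be upgraded to null controllability.
For a point in a three-dimensional body, the critical Gevrey order is $3/2$.
On a surface, every order $s>1$ suffices.
\end{remark}

%------------------------------------------------------------
\section{Conclusions}\label{sec:conclusions}
%------------------------------------------------------------
Using exact quadrature along tours with signed weights, we showed that
\begin{itemize}
\item[i)] one point, moving along a $C^\infty$ trajectory, suffices for null controllability of the heat equation in every dimension and in any time;
\item[ii)] for analytic metrics, a $k$-dimensional actuator can move in any Gevrey class of order $s>\max\{1,d/(2k+2)\}$;
\item[iii)] no motion of Gevrey order $s<d/(2k+2)$ achieves null controllability.
\end{itemize}

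Two cases are not decided by our arguments.
The first is the critical order $s=d/(2k+2)$ itself, which includes analytic curves on surfaces.
The second is the analytic class for $d<2k+2$, where the lower bound gives no obstruction but our cutoffs in time are not available.
Moreover, our theorems are existence results.
The tours depend on the eigenfunctions of $\X$, and the constants in the control cost are very large.
It would be interesting to know whether one explicit curve works for all metrics, and whether trajectories with moderate cost can be computed by optimization methods like those in \cite{EGNS21}.

\appendix
%------------------------------------------------------------
\section{Two interpolation lemmas}\label{sec:appendix}
%------------------------------------------------------------
Both statements are classical in nature.
We include the proofs to make the constants transparent.

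\begin{lemma}\label{lem:hermite}
Let $\mathcal C\subset[0,\frac18]$ have $N$ elements and put $A\coloneqq\sum_{x\in\mathcal C}\prod_{x'\in\mathcal C\setminus\{x\}}|x-x'|^{-1}$.
If $v$ is holomorphic near the closed unit polydisc in $\C^d$ and bounded by $H$ on it, then
\[
\max_{B_{1/4}}|v|\le A^d\max_{\mathcal C^d}|v|+3^d\,2^{-N}H .
\]
\end{lemma}

\begin{proof}
Let $\mathcal Iv$ be the tensor product Lagrange interpolant of $v$ on $\mathcal C^d$.
Points of $[-\frac14,\frac14]$ are within distance $1$ of all nodes, so that $|\mathcal Iv|\le A^d\max_{\mathcal C^d}|v|$ on $B_{1/4}$.
With $\omega(\zeta)\coloneqq\prod_{x\in\mathcal C}(\zeta-x)$, Hermite's formula in each variable reads
\[
\mathcal Iv(x)=\frac1{(2\pi\ii)^d}\oint_{|\zeta_1|=1}\cdots\oint_{|\zeta_d|=1}v(\zeta)\prod_{i=1}^d\Bigl(1-\frac{\omega(x_i)}{\omega(\zeta_i)}\Bigr)\frac{\mathrm d\zeta_i}{\zeta_i-x_i}.
\]
For $x\in B_{1/4}$, we have $|\omega(x_i)/\omega(\zeta_i)|\le(3/7)^N\le2^{-N}$ and $|\zeta_i-x_i|\ge3/4$.
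Subtracting Cauchy's formula for $v(x)$, we obtain
\[
|v(x)-\mathcal Iv(x)|\le(4/3)^d\bigl((1+2^{-N})^d-1\bigr)H\le3^d\,2^{-N}H.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:interp}
Let $Y\subset\R^m$ be a finite set with mutual distances at least $\rho$, and let $b_y\in[-1,1]$ for $y\in Y$.
Then there is an entire function $g$, real on $\R^m$, with $g(y)=b_y$ for all $y\in Y$ and
\[
\sup_{\R^m}|\partial^\alpha g|\le C(C/\rho)^{|\alpha|},\qquad|g(z)|\le C\exp\bigl(C|\operatorname{Im}z|/\rho\bigr),\quad z\in\C^m,
\]
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
By scaling, we may assume $\rho=1$.
For $\Lambda\ge1$, let
\[
\Theta(z)\coloneqq\prod_{i=1}^m\Bigl(\frac{\sin\Lambda z_i}{\Lambda z_i}\Bigr)^2 .
\]
On $\R^m$, we have $\Theta(z)\le\prod_i\min\{1,z_i^{-2}\}$, and this bound improves by the factor $\Lambda^{-2}$ if $|z|\ge1$.
Every half-open unit cube contains at most one point of $Y$.
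Hence, with a constant $C_m$,
\[
\sum_{y\in Y}\Theta(z-y)\le C_m,\quad z\in\R^m,\qquad\quad\sum_{y\in Y\setminus\{y'\}}\Theta(y'-y)\le C_m\Lambda^{-2},\quad y'\in Y .
\]
Fix $\Lambda$ with $C_m\Lambda^{-2}\le\frac12$.
Then the matrix $(\Theta(y'-y))_{y',y}$ is diagonally dominant, and there are real coefficients $|c_y|\le2$ such that $g\coloneqq\sum_yc_y\Theta(\cdot-y)$ takes the prescribed values.
This function is bounded by $2C_m$ on $\R^m$ and has exponential type at most $2\Lambda$ in each variable.
Bernstein's inequality gives the estimate for the derivatives, and Taylor expansion at $\operatorname{Re}z$ gives the one on $\C^m$.
\end{proof}

\end{document}
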